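\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\upshape{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\bri}{bri}
\DeclareMathOperator{\bra}{bra}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wind}{wind}

\title[Reeb flows and the bridge index of positive braids]{Weakly convex Reeb flows and the bridge index of positive braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

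\begin{document}
\begin{abstract}
We prove that the bridge and braid indices of the closure of any positive braid coincide. This settles a conjecture of Krishna--Morton. Combined with work of Miura and Reiter--von der Mosel, it shows that the elastic knot of every positive braid knot is a multiply covered circle. We deduce the result from a theorem in Hamiltonian dynamics: the two indices coincide for every closed orbit of a weakly convex Reeb flow on the tight three-sphere, and in particular for every periodic orbit on a strictly convex energy level in $\R^4$.
\end{abstract}

\maketitle

\section{Introduction}

A closed elastic wire that has been tied into a knot cannot relax to the once covered circle. The theory of elastic knots asks which shape it takes instead. In the model of Gerlach--Reiter--von der Mosel \cite{GRM}, one minimizes
\[
  \int_\gamma|\kappa|^2\,ds+\vartheta\,\mathcal R[\gamma]
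\]
among arclength-parametrized $H^2$ curves of length one in a tame knot class $K$, where $\kappa$ is the curvature and $\mathcal R$ the ropelength. A $C^1$ limit of minimizers along a sequence $\vartheta_j\to0$ is called an \emph{elastic knot} for $K$.

Two classical invariants enter here. The \emph{bridge index} $\bri(L)$ of a link $L$ is the least number of local maxima of a height function on a representative of $L$. The \emph{braid index} $\bra(L)$ of an oriented link is the least number of strands of a braid whose closure is $L$. One always has $\bri(L)\le\bra(L)$, and knots for which equality holds are called \emph{BB knots} \cite{DER}. Miura \cite[Theorem~1.1]{Miura}, using work of Reiter--von der Mosel \cite{RvdM}, recently proved that the only elastic knot for a BB knot class $K$ is the circle covered $\bri(K)$ times.

The reach of this theorem thus depends on a topological question: which knots are BB knots? Krishna--Morton \cite[Conjecture~1.10]{KM} conjectured that they include all \emph{positive braid knots}, that is, all knots that are closures of words in the standard generators $\sigma_i$ without inverses. We prove this conjecture, for links as well as knots.

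\begin{theorem}[Positive braids]\label{thm:main}
If $L$ is the closure of a positive braid, then $\bri(L)=\bra(L)$.
\end{theorem}

\begin{corollary}[Circular elastic knots]\label{cor:elastic}
Let $K$ be the class of a positive braid knot. Up to Euclidean isometries, the only elastic knot for $K$ is the round circle covered $\bri(K)$ times.
\end{corollary}

The proof does not compute the two indices separately. It starts from a position with $b$ bridges and produces a closed braid with at most $b$ strands. The main tool is a foliation of the four-ball by holomorphic discs.

\subsection{Background}

For torus knots, Theorem~\ref{thm:main} goes back to Schubert \cite{Schubert}. Krishna--Morton \cite[Theorem~1.3]{KM} proved it for $L$-space knots that are \emph{twist positive}, meaning that the positive braid contains a full twist. Himeno \cite{Himeno} then proved it for all twist positive knots, which is the strongest earlier result known to us.

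In the twist positive case the braid index is the number of strands \cite{FW}, so only a lower bound for the bridge index is needed. Krishna--Morton obtain it from the torsion order of knot Floer homology \cite{JMZ}. Without a full twist, neither ingredient is available. A minimal braid for a positive braid knot sometimes cannot be chosen positive \cite{Stoimenow}. Moreover, the torsion order of a connected sum is the maximum over the summands, whereas $\bri-1$ is additive. The equality of the two indices is also sensitive to the kind of positivity: the knot $10_{145}$ is fibered and strongly quasipositive, but has bridge index three and braid index four \cite{KM}.

Krishna--Morton also conjectured the equality for all $L$-space knots \cite[Conjecture~1.8]{KM}. Our theorem covers those that are positive braid knots; we do not prove that conjecture in general.

On the symplectic side, we use the filling by holomorphic discs of Gromov and Eliashberg \cite{Gromov,El90} and the neck-stretching construction of finite energy foliations by Hofer--Wysocki--Zehnder \cite{HWZ03}. The structure of such foliations for weakly convex flows is described in \cite[Section~7.2]{HWZ03} and \cite{dPHKS}. The new point is that the foliation can be produced from a prescribed bridge position, in such a way that the number of bridges controls how the binding links with $L$.

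\subsection{Closed orbits of weakly convex flows}

Let $S^3\subset\C^2$ be the unit sphere, $\lambda_0=\frac12\sum_j(x_j\,dy_j-y_j\,dx_j)$, and $\xi_0=\ker\lambda_0|_{S^3}$. We consider contact forms $\lambda=f\lambda_0$ on $S^3$ with $f>0$. For a closed, possibly multiply covered, Reeb orbit $\gamma$, let $\mu(\gamma)$ be its Conley--Zehnder index in a global trivialization of $\xi_0$, extended lower semicontinuously to degenerate orbits as in \cite{HWZ98}. For an integer $k$,
\begin{equation}\label{eq:index}
\mu(\gamma)\ge2k\iff
\begin{array}{l}\text{some nonzero solution of the linearized flow on $\xi_0$}\\ \text{winds more than $k$ times during one period.}\end{array}
\end{equation}
The form $\lambda$ is \emph{weakly convex} if $\mu(\gamma)\ge2$ for every closed orbit. Strictly convex energy levels in $\R^4$ are examples; for them one even has $\mu\ge3$ \cite{HWZ98}. We orient closed orbits by the flow.

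\begin{theorem}[Closed Reeb orbits]\label{thm:reeb}
Let $\lambda$ be weakly convex, and let $L$ be a finite union of simple closed Reeb orbits, none of which is an unknot of index $2$ or $3$. Then
\[
  \bri(L)=\bra(L).
\]
If moreover $\lambda$ is nondegenerate, there are a finite set $\cP$ of unknotted orbits of index $3$ and a finite set $\cQ$ of unknotted orbits of index $2$, with $\#\cP=\#\cQ+1$, such that
\begin{equation}\label{eq:formula}
  \bri(L)=\bra(L)=\sum_{P\in\cP}\lk(P,L)-\sum_{Q\in\cQ}\lk(Q,L).
\end{equation}
\end{theorem}

Since the unknot is a BB knot, \emph{every closed orbit of a weakly convex Reeb flow is a BB knot}. For example, $10_{145}$ never occurs as a periodic orbit on a strictly convex energy level. Theorem~\ref{thm:main} follows because positive braids are orbits of monotone twist systems, and these give weakly convex flows.

The first step towards Theorem~\ref{thm:reeb} is a statement in contact topology. Put
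\[
  h:=y_2\colon S^3\to[-1,1],\qquad \Lambda:=S^3\cap\{z_1=0\}.
\]
The characteristic foliation of each level sphere of $h$ has two singular points, and both lie on $\Lambda$.

\begin{theorem}[Transverse bridge position]\label{thm:transverse}
Let $L$ be a link positively transverse to $\xi_0$. There is a coorientation-preserving contactomorphism $\Phi$ of $(S^3,\xi_0)$ such that $\Phi(L)$ misses $\Lambda$ and $h|_{\Phi(L)}$ is a Morse function with exactly $2\bri(L)$ critical points.
\end{theorem}

We now outline the rest of the argument. Choose an almost complex structure on the four-ball for which a cylinder $Z$ over $L$ is holomorphic. Filling the level spheres by holomorphic discs extends $h$ to the ball, and the restriction of the extension to $Z$ has only saddle points. Consequently, a winding number attached to the derivative of the extension can only decrease as one moves into the ball along $Z$. On the boundary this number is at most $\bri(L)$. After stretching the neck, its value deep inside becomes the right-hand side of \eqref{eq:formula}. The limiting foliation is a tree of open books with disc pages, and summing these open books gives a closed braid with exactly that many strands.

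Theorem~\ref{thm:transverse} is proved in Section~\ref{sec:transverse}. Section~\ref{sec:discs} contains the holomorphic argument, and Section~\ref{sec:completion} completes the proofs.

\section{Bridge position for transverse links}\label{sec:transverse}

Without the link, the argument of this section is a version of Giroux's preparation lemma \cite[Section~2]{Gi00}. Our task is to keep the link transverse to both the contact planes and the level spheres. Throughout, $b:=\bri(L)$.

\subsection{Simple and separated levels}

Consider a tight contact form $\alpha=\beta_s+u_s\,ds$ on $S^2\times[-c,c]$ together with $2b$ vertical strands $\{p_i\}\times[-c,c]$. Put $\epsilon_i=1$ if the $i$th strand is oriented upwards and $\epsilon_i=-1$ otherwise. For a $1$-form $\beta$ and a function $v$ on $S^2$, write
\[
  \Delta(\beta,v):=v\,d\beta+\beta\wedge dv.
\]
The contact condition and the positive transversality of the strands read
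\begin{equation}\label{eq:contact}
  \Delta(\beta_s,u_s)-\beta_s\wedge\partial_s\beta_s>0,
  \qquad \epsilon_iu_s(p_i)>0.
\end{equation}
The characteristic foliation of the level $s$ is directed by the vector field dual to $\beta_s$ with respect to an area form. The sign of a singular point is the sign of $d\beta_s$, or equivalently of $u_s$. The level is \emph{convex} if $\Delta(\beta_s,v)>0$ for some $v$. Such a $v$ has the sign of $u_s$ at every singular point.

We use the following facts from Giroux's theory \cite{Gi91,Gi00}; see also \cite{Massot}.
\begin{enumerate}[label=(G\arabic*)]
\item No level has a closed leaf. On a convex level, $\{v=0\}$ is a single circle transverse to the foliation. If in addition the singular points are nondegenerate and there is no saddle connection, then the positive singular points and the stable separatrices of the positive saddles form a tree. The same holds for the negative singular points and the unstable separatrices of the negative saddles.
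\item After a generic small perturbation, all but finitely many levels are convex. An exceptional level has only nondegenerate singular points and exactly one saddle connection, which runs from a negative saddle to a positive saddle. The neighboring levels have no saddle connection. The perturbation may be kept away from given arcs of elliptic points and from convex levels near the ends.
\end{enumerate}

\begin{definition}
A level is \emph{separated} if there is a function $v$ with $\Delta(\beta_s,v)>0$ and $\epsilon_iv(p_i)>0$ for all $i$. We call such a $v$ a \emph{separating function}. A level is \emph{simple} if it has exactly two singular points, both nondegenerate and elliptic.
\end{definition}

Both conditions are open. Separating functions form a convex set, so they can be chosen smoothly over an interval of separated levels. On a simple level, (G1) and the Poincar\'e--Bendixson theorem show that every regular leaf runs from the source to the sink.

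We first reduce Theorem~\ref{thm:transverse} to this setting.

\begin{lemma}\label{lem:caps}
There are a smooth function $s\colon S^3\to[-1,1]$ and a number $c\in(0,1)$ with the following properties.
\begin{enumerate}
\item A neighborhood of $\{|s|\ge c\}$ is contactomorphic to a neighborhood of $\{|h|\ge c\}$, by a map taking $s$ to $h$ and $L$ into the complement of $\Lambda$.
\item The function $s|_L$ has exactly $2b$ critical points, all nondegenerate and contained in $\{|s|>c\}$.
\item The region $\{|s|\le c\}$ is a product $S^2\times[-c,c]$ meeting $L$ in vertical strands, and the levels $\pm c$ are separated.
\end{enumerate}
\end{lemma}

\begin{proof}
A bridge sphere cuts $L$ into two trivial tangles. Each is diffeomorphic to a ball with $b$ parallel, coherently oriented chords. Hence it is a regular neighborhood of an arc $\tau$ that crosses every strand once. We make $\tau$ Legendrian by a $C^0$-small isotopy. Near $\tau$ there are then coordinates with $\xi_0=\ker(dz-y\,dx)$, in which $\tau$ lies in the $x$-axis and the strands are vertical segments in $\{y=0\}$. The maps
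\[
  (x,y,z)\mapsto\bigl(k(x),\varepsilon y/k'(x),\varepsilon z\bigr),\qquad k'>0,\ \varepsilon>0,
\]
preserve this contact structure. So for any $x_1<\dots<x_b$ in $(-1,1)$, the cube $[-1,1]^3$ has a contact embedding into the chart under which the preimage of $L$ consists of the lines $\{x=x_i,\ y=0\}$.

Near each of the two critical points of $h$, choose a Darboux chart in which $\Lambda$ is the $z$-axis. For $c$ close to $1$, the corresponding cap $\{\pm h\ge c\}$ is a convex subset of the cube. The circle $\Lambda$ crosses the cap in an arc that carries one nondegenerate critical point of $h$ and ends at the two singular points of the boundary sphere. If the $x_i$ are small and nonzero, each of the $b$ lines also carries exactly one nondegenerate critical point in the cap, and ends near these singular points. The boundary sphere is convex, and is therefore separated.

The two embedded caps are regular neighborhoods of subarcs of the arcs $\tau$ containing all the crossing points. Their complement is thus a product in which $L$ is a product, and we extend $s$ accordingly.
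\end{proof}

A deformation of $\alpha$ is \emph{admissible} if it preserves \eqref{eq:contact} and is constant near $s=\pm c$. By Gray's theorem and the isotopy extension theorem for transverse links, it does not change the contactomorphism type of $(S^3,\xi,L)$. The following form of Giroux's flexibility supplies admissible deformations.

\begin{lemma}\label{lem:flex}
Let $I\subset(-c,c)$ be an open interval, and let $v_s$, $s\in I$, be functions with $\Delta(\beta_s,v_s)\ge0$ and $\epsilon_iv_s(p_i)\ge0$. Suppose that $\beta'_s=\beta_s$ outside a compact subset of $S^2\times I$ on which $\Delta(\beta_s,v_s)>0$ and $\Delta(\beta'_s,v_s)>0$. Then an admissible deformation replaces $\beta_s$ by $\beta'_s$.
\end{lemma}

\begin{proof}
Take a cutoff $\rho(s)\ge0$ supported in $I$ and equal to one on the compact set. Adding $N\rho v_s$ to $u_s$ preserves \eqref{eq:contact} for every $N\ge0$. If $N$ is large, we can then interpolate linearly from $\beta_s$ to $\beta_s'$.
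\end{proof}

\subsection{Removing the saddle connections}

\begin{proposition}\label{prop:either}
After an admissible deformation, and a change of the function $s$ preserving the conclusions of Lemma~\ref{lem:caps}, every level is simple or separated.
\end{proposition}

\begin{proof}
\emph{Step 1: Putting elliptic points on the strands.}
The levels near $\pm c$ have separating functions $v_s$. For any function $F$ we have $\Delta(\beta+v\,dF,v)=\Delta(\beta,v)$. A suitable choice of the $2$-jet of $F$ at $p_i$ makes $p_i$ an elliptic singular point of $\beta+v\,dF$. By Lemma~\ref{lem:flex}, we may therefore assume that all $p_i$ are elliptic points on a short interval of levels near each end, and that the levels from there to the ends are separated.

Between these two intervals we achieve the same by changing $s$. Subtract from $s$ a function that vanishes on the strands, has the required $2$-jet along them, and is supported so close to them that no critical point is created. Now every convex level in between is separated, because $p_i$ is a singular point of sign $\epsilon_i$. By (G2), we may assume that only finitely many levels are not separated. We treat each of them on its own, and shift $s$ so that it is the level $s=0$. Let its saddle connection run from $q_-$ to $q_+$.

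\emph{Step 2: Reduction to two saddles.}
For small $s\ne0$, consider the positive tree in (G1). Deleting the edge through $q_+$ leaves two trees, and these persist at $s=0$. They have disjoint disc neighborhoods $U$, containing all $p_i$ with $\epsilon_i=1$, with the following property. For $|s|\le3\delta$ the foliation points outwards along $\partial U$ and, after multiplying $\alpha$ by a positive function, $d\beta_s>0$ on $U$.

Let $v^U\ge0$ be supported in $U$, equal to one on a slightly smaller disc $U'$, and non-increasing along the leaves. Then $\Delta(\beta_s,v^U)\ge0$, with strict inequality on $U'$. Choose forms $\beta_s'$ that satisfy $d\beta'_s>0$ on $U'$, agree with $\beta_s$ outside a compact subset of $U'\times(-3\delta,3\delta)$, and for $|s|\le2\delta$ have a single zero in $U'$, of radial type. For this it suffices to continue the Liouville collar of $\partial U'$ inwards as a cone. Lemma~\ref{lem:flex} replaces $\beta_s$ by $\beta'_s$. The levels $s\ne0$ remain separated, as one sees by adding a large multiple of $v^U$ to a separating function.

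We do the same with the two negative discs. For $|s|\le2\delta$, the singular points are now four radial elliptic points and the saddles $q_\pm$.

\emph{Step 3: Cancelling the saddles.}
We apply the elimination technique of \cite{Gi91}, checking that it preserves separation. One stable separatrix of $q_+$ is not involved in the saddle connection. It is a smooth segment coming from a radial source. By the choice of $\beta'_s$, and after decreasing $\delta$, we may assume that this closed segment misses all $p_i$ for $|s|\le2\delta$.

Choose positively oriented coordinates $(x,y)$ near the segment, depending smoothly on $s$, in which the source is $(0,0)$, the saddle is $(1,0)$, and the axis $y=0$ is a union of leaves. In the coordinates $(x,y,s)$ write
\[
  \alpha=\beta_s+u_s\,ds,\qquad \beta_s=G\,dy-yA\,dx,
\]
and let $g,a$ be the restrictions of $G,A$ to the axis. Then $g>0$ on $(0,1)$, $g<0$ just outside $[0,1]$, and $a>0$ at $x=0,1$. Replacing $y$ by $ye^{k}$ with $k_x=Ng$ turns $a$ into $e^{-k}(a+Ng^2)$. So we may assume $A>0$ throughout.

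On the axis we have $\beta_s\wedge\partial_s\beta_s=0$, and the inequality $\Delta(\beta_s,w)>0$ reads
\begin{equation}\label{eq:axis}
  w(g_x+a)-gw_x>0.
\end{equation}
It holds for $w=u_s$ when $|s|\le2\delta$, and for a smooth family of separating functions $w=v_s$ when $\delta\le|s|\le2\delta$. Any solution of \eqref{eq:axis} is positive at $x=0,1$ and has negative derivative at each of its zeros in $(0,1)$. Hence it is positive on $[0,1]$. We fix a slightly larger interval on which all these functions $w$ are positive and at whose ends $g<0$.

For small $\eta>0$, take a smooth function $\phi$ with $0\le\phi'\le1$, $\phi(g)=g$ for $g\le-2\eta$, and $\phi(g)=-\eta$ for $g\ge0$. Then $|g\phi'(g)-\phi(g)|\le2\eta$, so
\begin{align*}
  w\bigl(\phi(g)_x+a\bigr)-\phi(g)w_x
  ={}&\phi'(g)\bigl(w(g_x+a)-gw_x\bigr)+\bigl(1-\phi'(g)\bigr)wa\\
  &+\bigl(g\phi'(g)-\phi(g)\bigr)w_x
\end{align*}
is positive for small $\eta$. Let $\rho(s)$ be a cutoff supported in $(-2\delta,2\delta)$ and equal to one on $[-\delta,\delta]$. Let $\chi$ be a cutoff with $\chi(0)=1$. Both take values in $[0,1]$. Consider
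\[
  \alpha+\tau\rho(s)\chi(y/\varepsilon)\bigl(\phi(g)-g\bigr)\,dy,\qquad 0\le\tau\le1.
\]
Since only the coefficient of $dy$ changes, no derivative of $\chi$ enters the contact condition or the expression $\Delta(\cdot,v_s)$. Up to an error $O(\varepsilon)$, each of them is a convex combination of the two positive expressions above. For small $\varepsilon$ the deformation is therefore admissible, and the levels with $|s|\ge\delta$ remain separated.

For $\tau=1$ and $|s|\le\delta$ no singular point remains in the strip, because $A>0$ and $\phi(g)<0$. The same construction for $-\alpha$ cancels $q_-$ against a sink. The levels with $|s|\le\delta$ are then simple.
\end{proof}

\begin{proposition}\label{prop:simple}
After a further admissible deformation, every level is simple.
\end{proposition}

\begin{proof}
The non-simple levels form a compact subset of the open set of separated levels. They are thus covered by finitely many disjoint intervals $I$ of separated levels such that the levels near $\partial I$ are simple. Fix such an $I$, with separating functions $v_s$. By (G1), the circle $\{v_s=0\}$ cuts the sphere into two discs.

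The foliations of a disc that point outwards along the boundary and have no closed leaf and a single nondegenerate singular point, a source, form a connected space. Indeed, one can flow backwards into a small neighborhood of the source and then deform to the linear part. Hence there is a family of simple foliations, transverse to the circles $\{v_s=0\}$, that agrees with the given family near $\partial I$. Each of them is divided by $\{v_s=0\}$ in the sense of \cite{Gi91}, and so is defined by a form $\beta_s'$ with $\Delta(\beta'_s,v_s)>0$. These defining forms constitute a convex set. We may therefore choose them smoothly in $s$, with $\beta'_s=\beta_s$ near $\partial I$, and apply Lemma~\ref{lem:flex}.
\end{proof}

\subsection{Comparison with the round sphere}

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
By Proposition~\ref{prop:simple} we may assume that all levels in $[-c,c]$ are simple. Their singular points form two arcs, and a small perturbation moves $L$ off these arcs. The complement $O$ of the two arcs in $S^2\times[-c,c]$ is foliated by characteristic lines, and the leaf space is a circle bundle over $[-c,c]$. Let $(s,\varphi)\in[-c,c]\times S^1$ be coordinates on the leaf space, with $\beta_s$ a positive multiple of $d\varphi$. Then on $O$,
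\[
  \xi=\ker(d\varphi+w\,ds)
\]
for some function $w$. The contact condition says that $w$ has nonzero derivative along each characteristic line. Hence $(s,\varphi,w)$ is a contact embedding of $O$ into $[-c,c]\times S^1\times\R$.

For the round sphere this embedding is onto. Indeed, writing $z_1=re^{i\theta}$ and $z_2=x+is$, we may take
\[
  \varphi=\theta-F,\qquad w=\partial_sF+\frac{x}{r^2},\qquad F:=\int_0^x\frac{s\,dx'}{1-s^2-x'^2},
\]
and $w\to\pm\infty$ at the two singular points.

Since $\mathrm{Diff}^+(S^1)$ is connected, we can choose $\varphi$ on $O$ to agree with the round coordinate near $s=\pm c$. Composing the two embeddings and using Lemma~\ref{lem:caps}(i), we obtain a contact embedding $\Phi$ of the complement of two compact arcs in $S^3$ into the round sphere. It satisfies $h\circ\Phi=s$ and maps $L$ off $\Lambda$.

Remove two disjoint open balls around the arcs, away from $L$. The complement of the image of what remains consists of two balls. Two tight contact structures on a ball that agree near the boundary are isotopic relative to the boundary \cite{El92}. Hence $\Phi$ extends from the complement of the removed balls to a contactomorphism of $S^3$.
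\end{proof}

\section{From holomorphic discs to closed braids}\label{sec:discs}

Let $\lambda$ and $L$ be as in Theorem~\ref{thm:reeb}, and put $b:=\bri(L)$.

\subsection{Counting tangencies}

Let $B\subset\C^2$ be the closed unit ball and $\omega=d\lambda_0$. We use the filling theorem of Gromov and Eliashberg in the following form, proved in \cite{GZ10} and \cite[Section~4]{GZ13}. The regularity of $J$ assumed there is automatic, because the discs are embedded and have Maslov index two \cite{HLS}.

\begin{theorem}[Filling by discs]\label{thm:filling}
Let $J$ be an $\omega$-compatible almost complex structure on $B$ with $J=i$ near $S^3$. Then $B\setminus\Lambda$ is smoothly foliated by embedded $J$-holomorphic discs of area at most $\pi$. The boundary of each disc lies on one level sphere of $h$, is transverse to its characteristic foliation, and winds once around $\Lambda$. The discs $\{z_2=\mathrm{const}\}$ lying in a collar on which $J=i$ belong to the foliation.
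\end{theorem}

We next construct the cylinder over $L$. By Theorem~\ref{thm:transverse} and approximation, a contactomorphism takes $L$ to a real-analytic transverse link $L_0$ that misses $\Lambda$ and on which $h$ has $2b$ critical points, all nondegenerate. Write $B\setminus\{0\}=(-\infty,0]\times S^3$ with $\omega=d(e^\varrho\lambda_0)$. Near $S^3$, the complexification of $L_0$ has the form $\{(\varrho,L_\varrho(t))\}$ for a family of transverse links $L_\varrho$. Choose $\chi$ with $0\le\chi'\le1$ such that $\chi(\varrho)=\varrho$ near $0$ and $\chi$ is constant for $\varrho\le-\varepsilon$. Put
\[
  Z:=\{(\varrho,L_{\chi(\varrho)}(t))\}.
\]
The surface $Z$ is symplectic, since $\lambda_0(\partial_tL)+\chi'\,d\lambda_0(\partial_\varrho L,\partial_tL)$ is positive both for $\chi'=0$ and for $\chi'=1$. It is complex near $S^3$, and for $\varrho\le-\varepsilon$ it is the cone over a link transversely isotopic to $L_0$.

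After pulling $\lambda$ back by a contactomorphism, we may assume that this link is $L$. After scaling $\lambda=f\lambda_0$ by a constant, the hypersurface $M:=\{e^\varrho=f\}$ lies in $\{\varrho<-\varepsilon\}$. We identify $(M,\lambda_0|_M)$ with $(S^3,\lambda)$.

If $\lambda$ is degenerate, we now replace it by a nearby nondegenerate form for which $L$ still consists of closed orbits. By compactness and the lower semicontinuity of $\mu$, all orbits of period at most $\pi$ still have index at least $2$, and the unknotted components of $L$ still have index at least $4$. Nothing more about $\lambda$ will be used.

Choose an $\omega$-compatible $J$ on $B$ that equals $i$ near $S^3$, is cylindrical and adapted to $\lambda$ near $M$, and makes $Z$ holomorphic outside $M$. We choose it generically, so that the following hold \cite{Dragnev,Wendl}.
\begin{enumerate}[label=(J\arabic*)]
\item Every somewhere injective finite energy curve in $\R\times M$, other than a trivial cylinder, is regular and has Fredholm index at least $1$.
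\item In the completed exterior of $M$, every punctured disc with embedded boundary on a level sphere of $h$ has nonnegative index, the level being counted as a parameter.
\end{enumerate}
For (J2) it suffices to perturb $J$ away from $Z$, $S^3$ and $M$. Indeed, such a curve crosses the region between $S^3$ and $M$ and is not contained in $Z$, so it has injective points in the perturbation region.

Let $J_n$ be obtained by inserting a neck $[-n,n]\times M$, with first coordinate $a$. Theorem~\ref{thm:filling} applies to $J_n$. Let $\cT_n$ be the tangent field of the resulting foliation. Let $h_n$ be the extension of $h$ that is constant on each disc. It is smooth and has no critical point off $\Lambda$. The complex-valued $1$-form
\[
  \nu_n:=dh_n\circ J_n+i\,dh_n
\]
is complex linear and has kernel $\cT_n$.

We identify $M$ with the middle level $\{0\}\times M$ of the neck. For a continuous complex function $F$ without zeros on $L$, let $\wind_LF$ be the sum of its winding numbers along the components of $L$.

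\begin{proposition}\label{prop:tangency}
If $\nu_n(\partial_a)$ has no zero on $L\subset M$, then $\wind_L\nu_n(\partial_a)\le b$.
\end{proposition}

\begin{proof}
Let $Z_n$ be the part of the stretched surface $Z$ that lies outside $M$. It is a union of $J_n$-holomorphic annuli. Since $\cT_n$ is integrable, Frobenius' theorem gives $d\nu_n=\theta_1\wedge\nu_n+\theta_2\wedge\bar\nu_n$ with smooth $1$-forms $\theta_1,\theta_2$. In a holomorphic coordinate $\zeta$ on $Z_n$ we have $\nu_n|_{Z_n}=F\,d\zeta$, and therefore
\[
  \partial_{\bar\zeta}F=c_1F+c_2\bar F
\]
with smooth coefficients. The function $F$ does not vanish identically, as $h$ is not constant on any component of $L_0$. By the similarity principle, its interior zeros are isolated and have positive index.

Let $\partial_t$ be a nonvanishing vector field on $Z_n$ that is positively tangent to the links $L_\varrho$ and to $L$. The function $\nu_n(\partial_t)$ has the same zeros as $F$, with the same indices. Choose $\varrho<0$ close to $0$ such that it has no zero on $L_\varrho$. Then
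\[
  \wind_L\nu_n(\partial_t)\le\wind_{L_\varrho}\nu_n(\partial_t).
\]
On $L_\varrho$, the imaginary part of $\nu_n(\partial_t)$ is $\partial_th_n$. For $\varrho$ close to $0$ this has exactly $2b$ zeros, because $h|_{L_0}$ has $2b$ nondegenerate critical points. So the right-hand side is at most $b$. On $L$, the vector $\partial_t$ is a positive multiple of the Reeb field $J_n\partial_a$, so the left-hand side is $\wind_L\nu_n(\partial_a)$.
\end{proof}

\subsection{The limit foliation}

We now let $n\to\infty$, following the method of \cite{HWZ03}.

\begin{lemma}\label{lem:types}
Let $x_n\to x$ in $\R\times M$. Along a subsequence, the disc of the $n$th foliation through $x_n$ converges near $x_n$ to an embedded curve through $x$ in $\R\times M$. Its limit orbits are simple and have period at most $\pi$, and it is of one of the following types:
\begin{enumerate}
\item a \emph{trivial} cylinder over an orbit of index $2$ or $3$;
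\item a \emph{flexible} plane, asymptotic to an orbit of index $3$;
\item a \emph{rigid} plane, asymptotic to an orbit of index $2$;
\item a \emph{rigid} cylinder, with positive limit of index $3$ and negative limit of index $2$.
\end{enumerate}
In the last three cases, the projection to $M$ is an immersion positively transverse to the Reeb field.
\end{lemma}

\begin{proof}
By the compactness theorem of symplectic field theory \cite{BEHWZ,Abbas}, a subsequence converges to a holomorphic building. The boundaries stay away from $\Lambda$, by the last assertion of Theorem~\ref{thm:filling}. By Stokes' theorem, all orbits in the building have period at most $\pi$, and every nonconstant component has boundary or a positive puncture.

By the maximum principle, the boundary of a nonconstant component is positively transverse to $\xi_0$, so it winds at least once around $\Lambda$. Hence exactly one component has boundary, and this boundary is embedded. That component is a disc with negative punctures at orbits $\gamma_1,\dots,\gamma_k$. Since the whole building is a disc, every other component has genus zero and exactly one positive puncture.

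Unpunctured discs move in a two-dimensional family, and a plane asymptotic to $\gamma$ has index $\mu(\gamma)-1$. By additivity of the index and (J2),
\[
  2-\sum_{j=1}^k\bigl(\mu(\gamma_j)-1\bigr)\ge0.
\]
Thus each $\gamma_j$ has index $2$ or $3$. Such orbits are simple, since an $m$-fold cover of an orbit of index at least $2$ has index at least $2m$.

Consider a nontrivial component in $\R\times M$ whose positive limit $\gamma$ has index $2$ or $3$. It is somewhere injective, because $\gamma$ is simple. If its negative limits are $\gamma'_j$, then (J1) gives
\[
  \mu(\gamma)-1-\sum_j\bigl(\mu(\gamma_j')-1\bigr)\ge1.
\]
This leaves only the cases (ii)--(iv). Descending through the building, we find that every component in a symplectization level is of one of the four types. This includes the component through $x$.

By \cite{HWZ95}, the asymptotic winding number is at most $1$ at the positive end and at least $1$ at a negative end. The number of zeros of the $\xi_0$-component of the differential equals the positive winding number, minus the negative ones, minus the Euler characteristic. In cases (ii)--(iv) it is thus at most zero, which proves the last assertion. Finally, a double point would persist in the approximating discs by positivity of intersections. So the curve is embedded.
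\end{proof}

The same index count has two further consequences. Up to translation, there are only finitely many rigid curves with limits of period at most $\pi$. A sequence of flexible planes with such limits subconverges, up to translation, either to a flexible plane or to a \emph{broken disc}, consisting of a rigid cylinder followed by a rigid plane.

We also need Siefring's intersection number $C*C'$ \cite{Siefring}. It depends only on the limit orbits and the relative homology classes. For distinct curves it is the number of intersections plus a nonnegative contribution from common limit orbits. His adjunction formula gives $C*C=0$ for an embedded plane with a simple limit of index $2$ or $3$. Since $H_2(M)=0$, it follows that
\begin{equation}\label{eq:star}
  C*C'=0\quad\text{for any two planes in Lemma~\ref{lem:types} with the same limit.}
\end{equation}

\begin{proposition}\label{prop:foliation}
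After passing to a subsequence, the limit curves form a foliation $\cF$ of $\R\times M$ whose leaves depend continuously on the point. The fields $\cT_n$ converge locally uniformly to its tangent field $\cT$. Moreover, $\cF$ is invariant under translation in $a$.
\end{proposition}

\begin{proof}
Pass to a subsequence along which the discs through each point $x_k$ of a countable dense set converge to a curve $C_k$. Two limits along the same subsequence are disjoint or equal, since an isolated intersection would persist in the foliation by discs. In particular, any limit $C$ along a further subsequence is disjoint from or equal to each $C_k$.

Let $C$ pass through $x$, and choose points $x_k\to x$ such that the $C_k$ converge near $x$ to a curve $C_\infty$. If $C_\infty\ne C$, then for large $k$ the curve $C_k$ would differ from $C$ and intersect it, which is impossible. So the limit curve through $x$ is unique. This proves the first two assertions.

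Let $C,C'$ be flexible leaves. If their limits differ, then $C*C'=0$ because they are disjoint. Otherwise $C*C'=0$ by \eqref{eq:star}. Hence any translate of $C$ that meets $C'$ is equal to $C'$. The trivial and rigid leaves project into a null set of $M$. So over almost every point of $M$ all leaves are flexible, and they are translates of each other. By continuity, the translate of every leaf is a leaf.
\end{proof}

The orbits whose trivial cylinders are leaves form a finite set, the \emph{binding}. It contains all limit orbits of leaves, since their trivial cylinders are limits of translates. A nontrivial leaf is not invariant under any nonzero translation. So the nontrivial leaves project to embedded surfaces that foliate the complement of the binding in $M$, transversely to the flow. From now on we use the same names for the projected leaves, and coorient them by the flow.

Approaching a binding orbit by flexible leaves, we see that it is either their limit orbit or the breaking orbit of a broken disc. In both cases it bounds an embedded plane, so it is an unknot of index $2$ or $3$. Consequently, \emph{$L$ is disjoint from the binding}.

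\subsection{The winding number}

The flexible leaves form an open set in $M$, and are parametrized locally by short segments of Reeb trajectories. Each component of this set is a \emph{family} of planes with a common limit $P$, parametrized by a circle or by an open interval. In the first case the family and $P$ fill $M$, and we have an open book with disc pages. In the second case, each end of the family converges to a broken disc.

A short Reeb segment that starts or ends on a rigid leaf otherwise meets only flexible leaves. Hence each side of each rigid leaf is approached by exactly one end of a family. The forward end of a family approaches both parts of its broken disc from behind. The forward ends therefore give a bijection between the rigid cylinders and the rigid planes at a binding orbit $Q$ of index $2$. Let $j(Q)\ge1$ be their common number.

We claim that $j(Q)\le2$. A rigid plane approaches $Q$ along an eigenfunction of the asymptotic operator with negative eigenvalue and winding number $1$. Since $\mu(Q)=2$, these eigenfunctions span a line. Suppose that two rigid planes approach along the same half-line. After a translation their leading terms agree, so their difference has smaller winding number. This gives a positive contribution to their intersection number, contradicting \eqref{eq:star}.

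We define
\[
  \cP:=\{\text{binding orbits of index }3\},\qquad
  \cQ:=\{\text{binding orbits $Q$ of index $2$ with }j(Q)=2\}.
\]

We now describe the foliation near a binding orbit $\gamma$. Take tubular coordinates $(t,z)$, with the meridian discs $\{t=\mathrm{const}\}$ tangent to $\xi_0$ along $\gamma$ and oriented by $\xi_0$. The leaves of $\cF$ through points close to $\{0\}\times\gamma$ are locally graphs $z=w(a,t)$. By translation invariance, the curves $a\mapsto w(a,0)$ are the trajectories of a continuous local flow on the meridian disc. Its velocity field $W$ vanishes only at the origin.

Suppose that $\gamma$ has index $3$. Then it is not a negative limit of any nontrivial leaf. By compactness, a leaf through a point very close to $\gamma$ stays close to $\gamma$ as $a$ increases, and is asymptotic to it. So the origin is attracting, and $W$ has index $1$.

Suppose that $\gamma=Q$ has index $2$. The rigid planes at $Q$ give $j(Q)$ incoming separatrices, and the rigid cylinders give $j(Q)$ outgoing ones. Any other leaf passing very close to $Q$ is flexible and close to a disc broken at $Q$. Its trace comes in along a separatrix of the first kind and leaves along one of the second kind. So there are $2j(Q)$ hyperbolic sectors, and $W$ has index $1-j(Q)$.

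\begin{proposition}\label{prop:winding}
For large $n$, the function $\nu_n(\partial_a)$ has no zero on $L$, and
\[
  \wind_L\nu_n(\partial_a)=\sum_{P\in\cP}\lk(P,L)-\sum_{Q\in\cQ}\lk(Q,L).
\]
\end{proposition}

\begin{proof}
Since $H^2(M;\Z)=0$, there is a continuous complex linear form $\nu$ along $M$ with kernel $\cT$. The projections of nontrivial leaves are immersed, so $\nu(\partial_a)$ vanishes exactly on the binding. By Proposition~\ref{prop:foliation}, we can write $\nu_n=f_n\nu_n'$ along $M$, where $\nu'_n\to\nu$ uniformly and $f_n\colon M\to\C\setminus\{0\}$ is continuous. Since $M$ is simply connected, $\wind_Lf_n=0$. For large $n$ it thus suffices to compute $\wind_L\nu(\partial_a)$.

On the meridian disc of a binding orbit, the vector $\partial_a+W$ is tangent to the leaves, so $\nu(\partial_a)=-\nu(W)$. Near the origin, $\nu$ restricts to an orientation-preserving isomorphism from the $z$-plane to $\C$. Hence the winding number of $\nu(\partial_a)$ along the meridian is the index of $W$. This index is $1$ for orbits in $\cP$, $-1$ for orbits in $\cQ$, and $0$ for the remaining binding orbits. In the complement of the binding, $L$ is homologous to the sum of the meridians weighted by the linking numbers. The formula follows.
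\end{proof}

\subsection{Assembling the braid}

The next lemma is the Murasugi sum \cite{Gabai} of two open books along a bigon.

\begin{lemma}\label{lem:sum}
For $i=1,2$, let $L_i$ be a closed braid with $n_i$ strands in a three-sphere, and let $E_i$ be a disc in the interior of a page that meets $L_i$ in $k$ points. Cut both spheres open along these discs. Glue the upper bank of each cut to the lower bank of the other, matching the points of the links. Then the resulting link is a closed braid with $n_1+n_2-k$ strands. Discs in other pages of the two braids become discs in pages of the new braid.
\end{lemma}

\begin{proof}
Thicken each cut to a thin box $E_i\times I$ containing $k$ vertical arcs. The operation removes the interiors of the two boxes and identifies their boundaries. Extend $E_i$ to the binding along an arc in the page that misses $L_i$. This changes the box only by an isotopy. The page is now $D_i=D_i'\cup E_i$, a union of two half-discs along an arc.

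Use one of the two gluing maps to identify $E_1$ and $E_2$ with a disc $E$. After an isotopy, $D_1'$ and $D_2'$ are attached to complementary arcs of $\partial E$. The other gluing map differs from the first by a braid in $E$, which we absorb into $L_1$. Let $w_i$ be the braid in $D_i$ obtained by reading $L_i$ from the top of its box around to the bottom.

Consider the closure of $w_1w_2$ in the disc $D_1'\cup E\cup D_2'$, with $w_1$ performed during the first half of the time and $w_2$ during the second. The region formed by $D_1'$ at all times and by $E$ during the first half is the first sphere with its box removed. Its complement is the second sphere with its box removed, and the two are glued as prescribed. The braid $w_1w_2$ has $n_1+n_2-k$ strands, and the last assertion is clear from the construction.
\end{proof}

\begin{proposition}\label{prop:braid}
We have $\#\cP=\#\cQ+1$, and $L$ is the closure of a braid with
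\[
  \sum_{P\in\cP}\lk(P,L)-\sum_{Q\in\cQ}\lk(Q,L)
\]
strands.
\end{proposition}

\begin{proof}
This is clear if the foliation is an open book, so assume that all families are intervals. Away from the binding, the planes of a family converge smoothly to the two broken discs. Near a binding orbit, the foliation is homeomorphic to the product of a circle with the planar picture described above. Hence a family at $P$, completed by its two broken discs, is a block $D\times[0,1]$ with $\partial D\times[0,1]$ collapsed onto $P$. Each end of the block consists of an outer annulus, which is a rigid cylinder, and an inner disc, which is a rigid plane. The link $L$ crosses all leaves positively. So it meets the block in a braid with $\lk(P,L)$ strands, and it meets a rigid plane at $Q$ in $\lk(Q,L)$ points.

The blocks at $P$ are arranged cyclically around $P$, and consecutive blocks share a rigid cylinder. Let $Q$ be the negative limit of this cylinder. If $j(Q)=1$, the two blocks also share the inner disc. If $j(Q)=2$, their inner discs are the two different rigid planes at $Q$, because planes and cylinders alternate around $Q$. In that case we glue the two inner discs abstractly, by a homeomorphism that fixes $Q$ and matches the points of $L$. In this way the blocks at $P$ close up to a three-sphere containing a closed braid with axis $P$ and $\lk(P,L)$ strands.

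Each $Q\in\cQ$ determines two discs in pages of these open books, one for each of its rigid cylinders. We recover $(M,L)$ by cutting along these two discs and regluing as in Lemma~\ref{lem:sum}, with $k=\lk(Q,L)$. Thus $M$ is a connected sum of spheres along a graph with vertex set $\cP$ and edge set $\cQ$. Since $M$ is connected and $H_1(M)=0$, this graph is a tree. Applying Lemma~\ref{lem:sum} once for each edge proves the proposition.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:reeb}]
By Propositions~\ref{prop:braid}, \ref{prop:winding} and \ref{prop:tangency}, for large $n$,
\[
  \bra(L)\le\sum_{P\in\cP}\lk(P,L)-\sum_{Q\in\cQ}\lk(Q,L)
  =\wind_L\nu_n(\partial_a)\le\bri(L).
\]
Since $\bri(L)\le\bra(L)$, equality holds throughout. If $\lambda$ is nondegenerate, it was changed only by a contactomorphism and a constant factor, which gives \eqref{eq:formula}.
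\end{proof}

It remains to realize positive braids by closed orbits. The relation between positive braids and monotone twist systems is well known; see \cite{Moser,GVV}, and \cite{KS} for a realization by Hamiltonians satisfying the Legendre condition. We give a direct construction in order to control the indices.

\begin{proposition}\label{prop:twist}
The closure of any positive braid is isotopic to a union of closed Reeb orbits, each of index at least $4$, of a weakly convex contact form on $(S^3,\xi_0)$.
\end{proposition}

\begin{proof}
Draw the closed braid diagram in $(\R/\Z)\times\R$ as a union of smooth graphs $y=y_k(t)$ that cross transversely and are straight near the crossings. The curves $(t,\dot y_k+iy_k)$ in $(\R/\Z)\times\C$ represent the braid. Indeed, at each crossing the difference of the two points passes the real axis counterclockwise, so all crossings are positive.

Choose a smooth function $V(t,y)$, periodic in $t$ and equal to $y^2/2$ for large $|y|$, such that $\ddot y_k=-V_y(t,y_k)$ for all $k$. This only prescribes $V_y$ along the graphs, consistently at the crossings. We may also make $V_{yy}$ as large as we wish along a fixed arc of each component. Let $\chi$ be a cutoff equal to one on $[-1,1]$, and put
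\[
  H(t,x+iy):=\tfrac12(x^2+y^2)+\chi(x/N)\bigl(V(t,y)-\tfrac12y^2\bigr).
\]
For large $N$ we have $H_{xx}>0$ everywhere, and the curves above solve $\dot x=-H_y$, $\dot y=H_x$. Outside a compact set, $H=|z|^2/2$.

Write $z_1=|z_1|e^{2\pi it}$ and consider, for large $E$, the hypersurface
\[
  Y:=\{\pi|z_1|^2+H(t,z_2)=E\}\subset\C^2.
\]
Near $z_1=0$ it coincides with an ellipsoid, so it is smooth. The derivative of the defining function along $\frac12(z_1,z_2)$ equals $E-H+\frac12z_2\cdot\nabla H$ on $Y$, which is positive for large $E$. So $Y$ is star-shaped, and $\lambda_0|_Y$ is a contact form for $\xi_0$.

Up to a time change, the Reeb flow on the solid torus $Y\setminus\{z_1=0\}$ is given by $\dot t=1$ together with the Hamiltonian flow of $H$ in $z_2$. Hence the closed braid is a union of Reeb orbits. The orbit $\{z_1=0\}$ and its covers have index at least $3$, as on an ellipsoid.

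Let $\gamma$ be any other closed orbit, going $m\ge1$ times around the solid torus. Its transverse linearized flow is the linearized flow of $H$ in the $z_2$-plane. Winding numbers in a global trivialization of $\xi_0$ exceed those in the $z_2$-plane by $m$. To see this, deform $H$ to $|z|^2/2$ and compare along the core of the solid torus in the resulting ellipsoid.

Since $H_{xx}>0$, a solution of the linearized equation can cross the real axis only counterclockwise. A solution starting on that axis therefore has positive winding in the $z_2$-plane, and \eqref{eq:index} gives $\mu(\gamma)\ge2m\ge2$. Along a component of the braid, Sturm's comparison theorem shows that this solution crosses the real axis at least three more times, provided that $V_{yy}$ was chosen large enough. It then winds more than once in the $z_2$-plane, so $\mu\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:elastic}]
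Theorem~\ref{thm:main} follows from Proposition~\ref{prop:twist} and Theorem~\ref{thm:reeb}. Thus every positive braid knot is a BB knot, and \cite[Theorem~1.1]{Miura} gives Corollary~\ref{cor:elastic}.
\end{proof}

\end{document}
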